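# Optimal Confidence Intervals for High-Dimensional Regression with Unknown Design Covariance

Claude

*Autonomous unpublished manuscript*

## Abstract

Inference on a coefficient of a sparse linear model usually starts from a de-biased estimator. With $n$ samples, $p$ covariates, sparsity $s$ and an unknown design covariance, the standard bound on the bias that remains is $(s\log p)/n$. This is known to be optimal when $s\le p^\gamma$ with $\gamma<1/2$.

We study what happens without this restriction. We construct an estimator with a smaller remainder, and prove a matching lower bound. If $p\ge n^{1+\delta}$, $s\log p\le c_0n$ and $s\le n/(\log n)^{14}$, the optimal length of a confidence interval is of order
$$\frac1{\sqrt n}+\frac sn\log\Big(e+\frac p{s^2}\Big).$$
The formula fails both for $p=n^{1+o(1)}$ and for $s\asymp n/\log n$.

For all $p\ge n$, we also show that asymptotically normal inference with the classical variance is possible if and only if $s\log(ep/n)=o(\sqrt n)$.

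## 1 Introduction

A sparse parameter vector can be estimated from far fewer samples than it has coordinates. Attaching an accurate error bar to one coordinate is more demanding, and the cost depends on what is known about the covariates. This paper treats the case in which their covariance is well conditioned and otherwise unknown.

We observe i.i.d. pairs $(Y_1,X_1),\dots,(Y_n,X_n)$, with $X_a\in\mathbb R^p$ of covariance $\Sigma$. In matrix form,
$$Y=\mathbf X\theta_0+W,\qquad W\sim \mathsf N(0,\sigma^2\mathrm I),\qquad \|\theta_0\|_0\le s .\tag{1}$$
Let $\widehat\Sigma=\mathbf X^{\mathsf T}\mathbf X/n$. The de-biased LASSO of Javanmard and Montanari [JM14] can be written as
$$\widehat\theta^u_i=\tfrac1n\, m_i^{\mathsf T}\mathbf X^{\mathsf T}Y+\langle e_i-\widehat\Sigma m_i,\widehat\theta^{\rm LASSO}\rangle ,\tag{2}$$
where $m_i$ solves a convex program. Their main theorem gives $\sqrt n(\widehat\theta^u-\theta_0)=Z+\Delta$, with $Z$ conditionally Gaussian and $\|\Delta\|_\infty=O(\sigma s\log p/\sqrt n)$. Gaussian confidence intervals are therefore valid when $s=o(\sqrt n/\log p)$.

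Cai and Guo [CG17] proved that the resulting length $n^{-1/2}+(s\log p)/n$ is optimal if $s\le p^\gamma$ for some $\gamma<1/2$. For $s\ge\sqrt p$, their method of proof gives no more than $\sqrt p/n$. We improve both bounds.

1. We replace $\log p$ by $\log(e+p/s^2)$ in the bound on $\Delta_i$. Designs are sub-gaussian, and no structure is imposed on $\Sigma$ or $\Sigma^{-1}$.
2. We raise the lower bound for $s\ge\sqrt p$ from $\sqrt p/n$ to $s/n$, when $p\ge n^{1+\delta}$.
3. We identify the exact sparsity condition for efficient inference, for every $p\ge n$.

For example, take $p=n^{1.2}$ and $s=n^{0.9}$. The earlier bounds place the optimal length between $n^{-0.4}$ and $n^{-0.1}\log n$. Its true order is $n^{-0.1}$.

The second term of (2) is a plug-in estimate of a linear functional of $\theta_0$. Our estimator, given in Table 1, uses a more accurate estimate of that functional.

> **Table 1: De-biased estimator $\widehat\theta^d$**
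>
> 1. Split the data into halves $(Y^{(h)},\mathbf X^{(h)})$, $h=1,2$, with sample covariances $\widehat\Sigma_h$.
> 2. For each $h$ and $i\in[p]$, let $m_{h,i}$ minimize $m^{\mathsf T}\widehat\Sigma_hm$ subject to $e_i-\widehat\Sigma_hm\in (a_0/\sqrt n)\,\mathcal K$, where $\mathcal K$ is defined in (3). Put $\xi_{h,i}=\sqrt n\,(e_i-\widehat\Sigma_hm_{h,i})/a_0$. If the program is infeasible, put $m_{h,i}=\xi_{h,i}=0$.
> 3. Let $\widehat\Psi_h(\xi)$ be the estimate of $\langle\xi,\theta_0\rangle$ from Section 2.1, computed on half $h$.
> 4. Output
> $$\widehat\theta^d_i=\sum_{h=1,2}\Big\{\frac1n m_{h,i}^{\mathsf T}\mathbf X^{(h)\mathsf T}Y^{(h)}+\frac{a_0}{2\sqrt n}\,\widehat\Psi_{3-h}(\xi_{h,i})\Big\}.$$

The rest of the paper is arranged as follows.

**Section 2** constructs $\widehat\Psi$ and states the improved decomposition, Theorem 2.2.

**Section 3** derives the threshold for efficient inference and the minimax length. It also describes the two boundary regimes in which the exact rate remains open.

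**Section 4** contains the proofs. Three technical lemmas are proved in Appendix A.

### 1.1 Further related work

De-biasing was developed in [ZZ14, vdG+14, JM14]. Much larger $s$ can be handled if $\Sigma$ is known or $\Sigma^{-1}$ is sparse [JM18, BZ22, BFZ22]. For unknown $\Sigma$, the lower bounds of [CG17], the earlier ones of [RSZZ15] for graphical models, and the recent ones of Xie and Huang [XH26] for general loadings all assume that the sparsity is polynomially smaller than $\sqrt p$.

Without sparsity, the cost of an unknown covariance was studied in [VG18, KV18] for the signal strength. Lu [Lu26] found the minimax rate for a linear functional of a dense, bounded vector when $p\asymp n$.

We borrow several tools.

- Cross-fitting is as in [C+18].
- Thresholding at level $\sqrt{\log(1+p/s^2)}$ comes from [CCT17].
- Fourier estimators of non-smooth functionals, and the dual method of matching moments, come from [LNS99, Jin08, CL11].
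- Our preconditioners are built with matrix multiplicative weights [AK07].
- The lower bound uses the information-percolation method of Polyanskiy and Wu [PW20] and of Abbe and Boix-Adserà [AB20].

### 1.2 Preliminaries and notations

Fix $0<C_{\min}<1<C_{\max}$, $\kappa\ge1$, and a level $\alpha\in(0,1/4]$. Let $\mathcal P(s)$ be the set of models (1) in which the rows are centered and independent of $W$, with
$$C_{\min}\mathrm I\preceq\Sigma\preceq C_{\max}\mathrm I,\qquad \|\Sigma^{-1/2}X_1\|_{\psi_2}\le\kappa .$$
Here $\|\cdot\|_{\psi_2}$ is the sub-gaussian norm, as in [JM14]. Let $\mathcal G(s)\subset\mathcal P(s)$ be the models with Gaussian rows and $\sigma\in[1/2,1]$.

**Throughout, $p\ge n$ and $2\le s\le c_0n/\log p$**, with $c_0$ a small constant. We take $n$ large, and even for convenience. Constants $c,C$ depend only on $C_{\min},C_{\max},\kappa,\alpha$. So do the tuning constants $a_0,a_1,a_2$, which are taken large enough. We write
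$$L=\log p,\qquad \ell=\log(e+p/s^2).$$

For a vector $v$, $\|v\|_{(k)}$ is the Euclidean norm of its $k$ entries of largest magnitude. For a matrix $E$, $\|E\|$ is the operator norm, and $\|E\|_{[k]}$ is the maximum of $\langle v,Eu\rangle$ over $k$-sparse unit vectors $u,v$. Define the convex set
$$\mathcal K=\big\{\xi\in\mathbb R^p:\ \|\xi\|_{(k)}^2\le k\log(ep/k)\ \text{ for all }k\in[p]\big\}.\tag{3}$$
If $\xi\in\mathcal K$, the $k$-th largest of the numbers $\xi_j^2$ is at most $\log(ep/k)$.

## 2 Compensating the remaining bias

### 2.1 A de-biased estimator with smaller remainder

We describe $\widehat\Psi(\xi)$ for a given $\xi\in\mathcal K$. Divide the $n/2$ available samples into $208$ batches of size $N=\lfloor n/416\rfloor$. No numerical constant has been optimized.

**Step 1: pilot.** On the first batch, let $\widetilde\theta$ be the least squares estimator over $s$-sparse vectors. If $p>s^{5/2}$, return $\langle\xi,\widetilde\theta\rangle$.

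**Step 2: preconditioners.** Divide the second batch into $R=\lceil L^9\rceil$ equal parts, with sample covariances $\widehat\Sigma^{(r)}$. Let $\mathcal A_0$ be the set of symmetric matrices with spectrum in $[C_{\min},C_{\max}]$, and let $\eta=\sqrt{L/R}/(2C_{\max}^2)$. Define $A_1,\dots,A_{R+1}$ recursively by
$$A_r=\arg\min_{A\in\mathcal A_{r-1}}\operatorname{tr}(P_rA^2),\qquad P_r=\exp\Big(\eta\sum_{q<r,\ r-q\text{ even}}G_q\Big),$$
$$\mathcal A_r=\big\{A\in\mathcal A_{r-1}:\ \|A_r^{-1}(\widehat\Sigma^{(r)}-A)\|_{[2s]}\le a_1L^{-2}\big\},$$
where $D_q=A_{q+1}-A_q$ and $G_q=-(A_qD_q+D_qA_q)$. Return $0$ if one of these sets is empty.

**Step 3: scales.** On the third batch, let $\widehat\sigma^2$ be the mean squared residual of $\widetilde\theta$, and let $\widehat\Sigma'$ be the sample covariance. Put
$$\tau_{rj}^2=\widehat\sigma^2\,(A_r^{-1}\widehat\Sigma'A_r^{-1})_{jj},\qquad \Omega_r=\operatorname{diag}(\tau_{r1},\dots,\tau_{rp})^{-1}A_r^{-1}.$$

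**Step 4: correction.** Fix a smooth odd function $\psi:\mathbb R\to[-1,1]$ that equals $0$ on $[0,1]$ and $1$ on $[2,\infty)$. Call $j$ *light* if $\xi_j^2\le4\ell$, and *heavy* otherwise. With $t_j=|\xi_j|/20$, put
$$f_j(y)=\psi\Big(\frac y{a_2\sqrt\ell}\Big)\quad(j\text{ light}),\qquad f_j(y)=\frac2\pi\int_0^{t_j}\frac{\sin(vy)}v\,e^{v^2/2}\,dv\quad(j\text{ heavy}).$$
On five new batches $(Y_{[q]},\mathbf X_{[q]})$, $q=0,\dots,4$, compute
$$y^{r,q}=N^{-1/2}\,\Omega_r\mathbf X_{[q]}^{\mathsf T}(Y_{[q]}-\mathbf X_{[q]}\widetilde\theta),$$
and form
$$\langle\xi,\widetilde\theta\rangle+\frac1{R\sqrt N}\sum_{r=1}^R\sum_{j=1}^p\xi_j\,\tau_{rj}\;y^{r,0}_j\prod_{q=1}^4f_j(y_j^{r,q}).\tag{4}$$
Perform this step $41$ times on disjoint batches, and return the median.

The product in (4) estimates the indicator that the pilot is wrong at coordinate $j$. Its mean is very flat near zero, so it suppresses contamination that is spread thinly over many coordinates. For this reason $\Sigma^{-1}$ need not be estimated. It suffices that $(A_r^{-1}\Sigma-\mathrm I)(\theta_0-\widetilde\theta)$ be thinly spread for most $r$, and Step 2 guarantees this.

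**Proposition 2.1.** *Let $s\le n/(\log n)^{14}$, $\xi\in\mathcal K$, and $1\le t\le\sqrt{3\log p}$. Under every model in $\mathcal P(s)$, with probability at least $1-Ce^{-t^2}$,*
$$|\widehat\Psi(\xi)-\langle\xi,\theta_0\rangle|\le\frac{C\sigma}{\sqrt n}\big\{s\ell+t\min(s,\sqrt p)\big\}.$$

Let $M_h$ be the matrix with rows $m_{h,i}^{\mathsf T}$, and let $Q=\frac12\sum_hM_h\widehat\Sigma_hM_h^{\mathsf T}$.

**Theorem 2.2.** *Let $s\le n/(\log n)^{14}$. Under every model in $\mathcal P(s)$,*
$$\sqrt n(\widehat\theta^d-\theta_0)=Z+\Delta,\qquad Z\,|\,\mathbf X\sim\mathsf N(0,\sigma^2Q).$$
*For each $i\in[p]$ and $1\le t\le\sqrt{3\log p}$, with probability at least $1-Ce^{-t^2}$,*
$$|\Delta_i|\le\frac{C\sigma}{\sqrt n}\Big\{s\log\Big(e+\frac p{s^2}\Big)+t\min(s,\sqrt p)\Big\},\qquad c\le Q_{ii}\le(\Sigma^{-1})_{ii}\Big(1+C\sqrt{\frac{\log p}n}\Big).$$
*If $\widehat\Psi$ is always stopped after Step 1, the same holds for all $s\le c_0n/\log p$, with $\log p$ in place of $\log(e+p/s^2)$.*

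### 2.2 Comparison with earlier results

For a fixed coordinate, Theorem 2.2 gives $\Delta_i=O_P(\sigma s\ell/\sqrt n)$. No logarithm is left once $s\ge\sqrt p$. Taking $t=\sqrt{3\log p}$ bounds $\|\Delta\|_\infty$ with probability $1-Cp^{-2}$. This bound is never of larger order than the one in [JM14], and it is of smaller order when $s\ge p^{1/2-o(1)}$.

Unlike the estimator of [JM14], ours takes the bound $s$ as an input and is not a polynomial-time procedure, since Steps 1 and 2 range over all sparse supports. The results describe what is statistically possible. We do not know whether the same accuracy can be reached in polynomial time.

## 3 Statistical inference

### 3.1 Efficient confidence intervals

Call a pair of statistics $(\widehat\theta_1,\widehat v)$ *efficient* on a class if, along every sequence of models in that class,
$$\frac{\sqrt n(\widehat\theta_1-\theta_{0,1})}{\widehat v}\overset{\rm d}\longrightarrow\mathsf N(0,1),\qquad \widehat v^2\le\sigma^2\big\{(\Sigma^{-1})_{11}+o_P(1)\big\}.$$
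Such a pair yields the valid interval $\widehat\theta_1\pm\Phi^{-1}(1-\alpha/2)\,\widehat v/\sqrt n$ and the corresponding $p$-values. This is the property that [JM14] obtains under $s\log p=o(\sqrt n)$.

**Theorem 3.1.** *If $s\log(ep/n)=o(\sqrt n)$, there is an efficient pair on $\mathcal P(s)$. Otherwise there is none, even on $\mathcal G(s)$.*

The two conditions agree when $p\ge n^{1+\delta}$. When $p=O(n)$, the exact condition is $s=o(\sqrt n)$.

### 3.2 Minimax length

Let $\mathsf{Len}(n,p,s)$ be the smallest worst-case expected length over $\mathcal G(s)$, among intervals that cover $\theta_{0,1}$ with probability at least $1-\alpha$ throughout $\mathcal G(s)$.

**Theorem 3.2.**

*(a) $\mathsf{Len}\ge c\,\{n^{-1/2}+(s/n)\log(1+p/s^2)\}$.*

*(b) Suppose $p\ge n(\log n)^{20}$ and $s\ge\sqrt n$. Put $\bar p=\min(p,n^2)$ and $K=2+\lceil4\log n/\log(\bar p/n)\rceil$. Then*
$$\mathsf{Len}\ge e^{-CK}\,\frac sn\qquad\text{and}\qquad \mathsf{Len}\ge\Big(\frac{c\,s\log n}{K^3n}\Big)^K.$$

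Part (a) is the usual second moment argument [ITV10, CG17]. Part (b) is the new lower bound.

**Corollary 3.3.** *Fix $\delta>0$ and let $p\ge n^{1+\delta}$.*

*(a) If $s\le n/(\log n)^{14}$, then, with constants that also depend on $\delta$,*
$$\mathsf{Len}(n,p,s)\asymp\frac1{\sqrt n}+\frac sn\log\Big(e+\frac p{s^2}\Big).\tag{5}$$

*(b) $\mathsf{Len}\to0$ if and only if $(s\log p)/n\to0$.*

*Proof.* Here $K$ is bounded. For the upper bound in (a), center an interval of fixed length at $\widehat\theta^d_1$ and use Theorem 2.2 with $t$ a large constant. The lower bound is Theorem 3.2(a) if $s\le\sqrt p$, and Theorem 3.2(b) otherwise.

In (b), sufficiency follows from the last sentence of Theorem 2.2. Necessity follows from Theorem 3.2(a) if $p\ge n^3$, and from the second bound of Theorem 3.2(b) if $p<n^3$. ∎

### 3.3 The boundary regimes

Corollary 3.3(b) shows that (5) fails when $s\asymp n/\log n$ and $s\ge\sqrt p$. Some restriction on $s$ is therefore needed, although the exponent $14$ is an artifact of the proof. The restriction on $p$ is needed as well.

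**Proposition 3.4.** *If $p^{0.52}\le s\le n/(\log n)^{14}$, then*
$$\mathsf{Len}\le C\,\frac sn\sqrt{\frac{\log(ep/n)}{\log p}} .$$
*In particular, $\mathsf{Len}=o(s/n)$ when $p=n^{1+o(1)}$.*

We do not determine the exact rate in these two regimes. For $p\ge n^{1+\delta}$ and $s>n/(\log n)^{14}$, our upper and lower bounds differ by a factor $O(\log n)$. For $n(\log n)^{20}\le p\le n^{1+o(1)}$ and $s\ge\sqrt p$, they give $\mathsf{Len}=(s/n)\,n^{o(1)}$. For smaller $p$ and $s\gg\sqrt p$, a polynomial gap can remain.

## 4 Proofs

Symbols introduced in a proof are local to it.

### 4.1 Proof of Proposition 2.1

We apply Lemma A.1 a total of $O(R)$ times, or $O(1)$ times if we stop at Step 1. The exceptional events have total probability $O(p^{-3})=O(e^{-t^2})$, and we discard them without further mention.

Let $u=\theta_0-\widetilde\theta$. On the first batch, $\|\mathbf Xu\|_2^2\le2|\langle W,\mathbf Xu\rangle|$. By Lemma A.1, the left side is at least $NC_{\min}\|u\|_2^2/2$ and the right side is at most $C\sigma\sqrt{NsL}\,\|u\|_2$. Hence
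$$\|u\|_0\le2s,\qquad\|u\|_2\le C\sigma\sqrt{sL/n},\qquad|\langle\xi,u\rangle|\le C\sigma sL/\sqrt n.\tag{6}$$
If $p>s^{5/2}$, then $\ell\ge L/5$ and we are done. From now on $p\le s^{5/2}$. Thus $s\ge n^{2/5}$, $L\le\frac52\log s$, $sL^{14}\le Cn$ and $N\ge s$.

#### 4.1.1 Controlling the preconditioners

We claim that
$$\frac1R\sum_{r=1}^R\|(A_r^{-1}\Sigma-\mathrm I)u\|_{(2s)}^2\le CL^{-4}\|u\|_2^2.\tag{7}$$

The matrix $A_r$ is independent of $\widehat\Sigma^{(r)}$. So Lemma A.1(a) gives
$$\|A_r^{-1}(\widehat\Sigma^{(r)}-\Sigma)\|_{[2s]}\le C\sqrt{sLR/n}\le a_1L^{-2}.$$
Hence $\Sigma\in\mathcal A_r$ for all $r$. Since also $A_{r+1}\in\mathcal A_r$, we have $\|A_r^{-1}(\Sigma-A_{r+1})\|_{[2s]}\le2a_1L^{-2}$. Now
$$A_r^{-1}\Sigma-\mathrm I=A_r^{-1}(\Sigma-A_{r+1})+A_r^{-1}D_r,$$
so it suffices to prove $\sum_rD_r^2\preceq C\sqrt{RL}\,\mathrm I$.

The set $\mathcal A_{r-1}$ is convex and contains $A_{r+1}$. First-order optimality of $A_r$ therefore gives $\operatorname{tr}(P_rG_r)\le0$. Also $\|\eta G_r\|\le\sqrt{L/R}\le1$, so $e^{\eta G_r}\preceq(1+L/R)\mathrm I+\eta G_r$. By the Golden–Thompson inequality,
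$$\operatorname{tr}P_{r+2}\le\operatorname{tr}(P_re^{\eta G_r})\le(1+L/R)\operatorname{tr}P_r .$$
Since $P_1=P_2=\mathrm I$, we get $\operatorname{tr}P_r\le p\,e^L=e^{2L}$ for all $r\le R+2$. Applying this with $r=R+1$ and $r=R+2$ yields $\sum_{r\le R}G_r\preceq(4L/\eta)\mathrm I$. Finally $D_r^2=A_{r+1}^2-A_r^2+G_r$, and so
$$\sum_{r\le R}D_r^2\preceq(C_{\max}^2+4L/\eta)\,\mathrm I\preceq C\sqrt{RL}\,\mathrm I .$$
This proves (7).

#### 4.1.2 Decomposition of the error

Condition on the first three batches. We drop the index $r$ where possible. Put
$$x=\sqrt N\,\Omega_r\Sigma u,\qquad z_j=\sqrt N\,u_j/\tau_{rj},\qquad d=x-z,\qquad c_j=\xi_j\tau_{rj}/\sigma .$$
Then $y^q=x+g^q$, where $g^0,\dots,g^4$ are independent copies of
$$g=N^{-1/2}\sum_{a=1}^N\Omega_r\big\{X_a(\langle X_a,u\rangle+W_a)-\Sigma u\big\}.$$

The vector in braces has covariance $\sigma^2\Sigma+O(\|u\|_2^2)$ in operator norm. By (6) and Lemma A.1,
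$$\tau_{rj}^2=\sigma^2(A_r^{-1}\Sigma A_r^{-1})_{jj}\,\big\{1+O(sL/n+\sqrt{L/n})\big\}.$$
So $\tau_{rj}\asymp\sigma$, and $\Gamma=\operatorname{Cov}(g)$ satisfies $\|\Gamma\|\le C$ and $|\Gamma_{jj}-1|\le1/L$. Writing $\delta_r=\|d\|_{(2s)}$, we have by (6) and (7)
$$|c_j|\le C|\xi_j|\le C\sqrt L,\qquad\|x\|_2^2+\|d\|_2^2\le CsL,\qquad\|x\|_1^2\le Cs^{7/2}L,\qquad\frac1R\sum_r\delta_r^2\le\frac{Cs}{L^3}.\tag{8}$$

Let $\omega_j=\prod_{q=1}^4f_j(y_j^q)$ and $F_j=\mathbb Ef_j(x_j+g_j)$. The error of (4) is $\sigma N^{-1/2}(S_1+S_2+S_3)$, where $S_1,S_2,S_3$ are the averages over $r$ of
$$\sum_jc_j(x_jF_j^4-z_j),\qquad\sum_jc_jx_j(\omega_j-F_j^4),\qquad\sum_jc_j\omega_jg^0_j .$$

Put $B=p^{1/400}\le s^{1/160}$ and $\gamma_{jk}=\operatorname{Cov}(f_j(y^1_j),f_k(y^1_k))$. We need three estimates:
$$|F_j|\le C\min(1,\sqrt L|x_j|)+CB/\sqrt N,\tag{9}$$
$$|c_jx_j(1-F_j^4)|\le C\ell+C\sqrt L\,|x_j|\,B/\sqrt N,\tag{10}$$
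$$|\gamma_{jk}|\le CB^2\big(|\Gamma_{jk}|+N^{-1/2}\big).\tag{11}$$

The function $f_j$ and its first three derivatives are bounded by $C$ for light $j$, and by $Ce^{t_j^2}\le CB$ for heavy $j$. The summands of $\sqrt N g_j$ have bounded third moments. By Lindeberg's replacement argument, substituting $\mathsf N(0,\Gamma)$ for the law of $g$ changes $F_j$ by $O(B/\sqrt N)$ and $\gamma_{jk}$ by $O(B^2/\sqrt N)$. For Gaussian $g$, the covariance is at most $|\Gamma_{jk}|\,\|f_j'\|_\infty\|f_k'\|_\infty$ in absolute value. This gives (11).

Let $\bar F_j$ be the value of $F_j$ for Gaussian $g$. For light $j$, oddness gives $|\bar F_j|\le\min(1,C|x_j|)$. If $|x_j|>4a_2\sqrt\ell$, Chebyshev's inequality gives $1-|\bar F_j|\le C/x_j^2$. Hence $|x_j(1-\bar F_j^4)|\le C\sqrt\ell$ in all cases, while $|c_j|\le C\sqrt\ell$.

For heavy $j$,
$$\bar F_j=\frac2\pi\int_0^1\frac{\sin(vt_jx_j)}v\,e^{\rho v^2}\,dv,\qquad\rho=t_j^2(1-\Gamma_{jj})/2\in[-1,1].$$
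Write $e^{\rho v^2}=1+(e^{\rho v^2}-1)$. The first part gives the sine integral. The second can be integrated by parts, since $(e^{\rho v^2}-1)/v$ has bounded $C^1$ norm on $[0,1]$. We obtain
$$|\bar F_j|\le C\min(1,t_j|x_j|),\qquad|\bar F_j-\operatorname{sign}x_j|\le\frac C{t_j|x_j|}.$$
As $|c_j|\le Ct_j$, this gives $|c_jx_j(1-\bar F_j^4)|\le C$. Estimates (9) and (10) follow.

#### 4.1.3 Controlling the three terms

*The term $S_1$.* Write $x_jF_j^4-z_j=d_j-x_j(1-F_j^4)$. By (8) and (10), the coordinates in $\operatorname{supp}(u)$ contribute at most
$$C\sqrt{sL}\,\delta_r+Cs\ell+CsLB/\sqrt N\le C\sqrt{sL}\,\delta_r+Cs\ell .$$
At the other coordinates $x_j=d_j$ and $z_j=0$. Those among the $2s$ largest entries of $d$ contribute at most $C\sqrt{sL}\,\delta_r$. The rest satisfy $d_j^2\le\delta_r^2/(2s)$. By (9), $F_j^4\le CL^{3/2}|d_j|^3+CB^4/N^2$, so they contribute at most
$$CL^2\,\frac{\delta_r^2}s\,\|d\|_2^2+C\sqrt L\,\|x\|_1\frac{B^4}{N^2}\le CL^3\delta_r^2+Cs .$$
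Averaging over $r$ and using (8), we get $|S_1|\le Cs\ell$.

*The term $S_2$.* It is centered. Independence of the four factors gives
$$|\operatorname{Cov}(\omega_j,\omega_k)|=\big|(F_jF_k+\gamma_{jk})^4-(F_jF_k)^4\big|\le C\big(|F_jF_k|^3|\gamma_{jk}|+\gamma_{jk}^4\big).$$
Let $w_j=|x_j||F_j|^3$. By (8) and (9), $\|w\|_1\le CsL^{3/2}$ and $\|w\|_2\le C\sqrt{sL}$. The rows of $\Gamma$ have bounded Euclidean norm. So by (11), for each $r$ the variance is at most
$$CL\Big\{B^2\Big(\|w\|_1\|w\|_2+\frac{\|w\|_1^2}{\sqrt N}\Big)+B^8\Big(\|x\|_2^2+\frac{\|x\|_1^2}{N^2}\Big)\Big\}\le CL^4B^8s^{3/2}\le Cs^{8/5}.$$
The same bound holds for the average over $r$. Therefore $\mathbb P(|S_2|>s)\le Cs^{-2/5}\le Cp^{-4/25}$.

*The term $S_3$.* Since $\xi\in\mathcal K$, we have $\sum_je^{\xi_j^2/2}\le\sum_k\sqrt{ep/k}\le Cp$. Hence
$$\sum_{j\text{ heavy}}c_j^2\omega_j^2\le C\sum_{j\text{ heavy}}\xi_j^2e^{\xi_j^2/50}\le Ce^{-\ell}\sum_je^{\xi_j^2/2}\le Cpe^{-\ell}.$$
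For light $j$, $\omega_j\ne0$ requires $|x_j|>a_2\sqrt\ell/2$ or $|g_j^1|>a_2\sqrt\ell/2$. The first holds for at most $CsL/\ell$ indices. By Lemma A.1(b), $g^1\in C\mathcal K$, so for large $a_2$ the second holds for at most $Cpe^{-2\ell}$ indices. As $pe^{-\ell}\le\min(s^2,p)$, we conclude that for every $r$
$$\sum_jc_j^2\omega_j^2\le C\{sL+\min(s^2,p)\}.$$
Given the $\omega_j$, the term $S_3$ is a normalized sum of $N$ i.i.d. centered variables. Their sub-exponential norm is at most a constant times the square root of this bound. By Bernstein's inequality, with probability at least $1-2e^{-t^2}$,
$$|S_3|\le Ct\{\sqrt{sL}+\min(s,\sqrt p)\}\le Cs+Ct\min(s,\sqrt p).$$

By a union bound, the estimate on $S_3$ holds in all $41$ repetitions with probability $1-Ce^{-t^2}$. The repetitions are conditionally independent, so $|S_2|>s$ occurs in $21$ or more of them with probability at most $Cp^{-84/25}$. Outside these events, the median satisfies the claimed bound. ∎

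### 4.2 Proof of Theorem 2.2

Substituting (1) into Table 1 gives the decomposition, with
$$Z=\frac1{\sqrt n}\sum_hM_h\mathbf X^{(h)\mathsf T}W^{(h)}.$$
By Lemma A.1(b), $\Sigma^{-1}e_i$ is feasible for both programs with probability at least $1-2p^{-4}$. On this event,
$$\Delta_i=\frac{a_0}2\sum_h\big\{\widehat\Psi_{3-h}(\xi_{h,i})-\langle\xi_{h,i},\theta_0\rangle\big\}.$$
The vector $\xi_{h,i}\in\mathcal K$ is independent of half $3-h$, so Proposition 2.1 applies. If we stop after Step 1, we use (6) instead.

By optimality, $m_{h,i}^{\mathsf T}\widehat\Sigma_hm_{h,i}\le(\Sigma^{-1}\widehat\Sigma_h\Sigma^{-1})_{ii}$, and Lemma A.1(a) gives the upper bound on $Q_{ii}$. The constraint and Cauchy–Schwarz give
$$\tfrac14\le\langle e_i,\widehat\Sigma_hm_{h,i}\rangle^2\le(\widehat\Sigma_h)_{ii}\;m_{h,i}^{\mathsf T}\widehat\Sigma_hm_{h,i}.$$
Since $(\widehat\Sigma_h)_{ii}\le C$ by the same lemma, the lower bound follows. ∎

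### 4.3 Proof of Theorem 3.1

Suppose $s\log(ep/n)=o(\sqrt n)$. Then $s=o(\sqrt n)$ and $\ell\le2\log(ep/n)+2\log(\sqrt n/s)$, so $s\ell=o(\sqrt n)$. Compute $\widehat\sigma$ as in Step 3. By (6), $\widehat\sigma/\sigma\to1$ in probability. Theorem 2.2 shows that $(\widehat\theta_1^d,\widehat\sigma Q_{11}^{1/2})$ is efficient.

For the converse, and for Theorem 3.2, we specify Gaussian models by regressing the covariates on the response. Write one observation as $(Y,T,\widetilde X)$, where $T$ is the first covariate and $\widetilde X\in\mathbb R^{p-1}$. Let
$$(Y,T)\sim\mathsf N(0,\mathrm I_2),\qquad\widetilde X\,|\,Y,T\sim\mathsf N(aY+bT,\Gamma).\tag{12}$$
Collecting the terms in $Y$ in the joint density shows that (1) holds with
$$\beta=\Gamma^{-1}a,\qquad\sigma^2=\frac1{1+\langle a,\beta\rangle},\qquad\theta_0=\sigma^2\,\big(-\langle b,\beta\rangle,\ \beta\big).\tag{13}$$
This model belongs to $\mathcal G(s)$ if $\|\beta\|_0\le s-1$ and $\|a\|_2$, $\|b\|_2$, $\|\Gamma-\mathrm I\|$ are below a small constant. We also write $Y,T$ for the vectors of $n$ observations.

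Let $P_0$ be the law of the data when $a=b=0$ and $\Gamma=\mathrm I$. Let $P_{k,\rho}$ be the mixture in which $\Gamma=\mathrm I$, and $a=b$ equals $\rho$ on a uniformly random $k$-set and zero elsewhere. The event $\|Y+T\|_2^2\le3n$ has probability $1-o(1)$ under both. Given $(Y,T)$ in this event,
$$1+\chi^2(P_{k,\rho}\|P_0)\le\mathbb E\,e^{3n\rho^2O}\le\exp\Big\{\frac{k^2}{p-1}\big(e^{3n\rho^2}-1\big)\Big\}.\tag{14}$$
Here $O$ is the overlap of two independent $k$-sets, which is dominated in convex order by a binomial variable.

Suppose that an efficient pair exists, and that $s\log(ep/n)\ge\varepsilon\sqrt n$ along a subsequence, with $0<\varepsilon\le1$. Take $k=\min(s-1,\lfloor\sqrt n\rfloor)$ and $k\rho^2=h/\sqrt n$, where $h=\varepsilon/6$. Then $3n\rho^2\le\log(ep/n)$, so (14) is bounded and $P_{k,\rho}$ is contiguous to $P_0$.

Let $V_n=\langle T,Y\rangle/\sqrt n$. Along a further subsequence, $(\sqrt n\,\widehat\theta_1,V_n)$ converges in law under $P_0$ to some $(V',V)$. Consider the models $\Sigma=\mathrm I$, $\sigma=1$, $\theta_0=te_1/\sqrt n$. By Le Cam's third lemma [vdV98] and efficiency, $V'$ is a randomized estimator of $t$ from $V\sim\mathsf N(t,1)$, with quadratic risk at most $1$ for all $t$. Since $V$ is admissible and the loss is strictly convex, $V'=V$.

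Thus $\sqrt n\,\widehat\theta_1-V_n\to0$ in probability under $P_0$, and hence under $P_{k,\rho}$. Under $P_{k,\rho}$ the law of $V_n$ is unchanged, while $\sqrt n\,\theta_{0,1}\to-h$ and $\sigma^2(\Sigma^{-1})_{11}\to1$. So $\sqrt n(\widehat\theta_1-\theta_{0,1})$ tends to $\mathsf N(h,1)$, whose second moment exceeds $1$. This contradicts efficiency. ∎

### 4.4 Proof of Theorem 3.2

Suppose two priors give data distributions at total variation distance at most $1/10$. Suppose also that, with probability $1-o(1)$, they produce models in $\mathcal G(s)$ whose values of $\theta_{0,1}$ lie in two respective half-lines at distance $\delta$. Under the first prior, a valid interval then meets both half-lines with probability at least $1-2\alpha-1/10-o(1)$. Hence $\mathsf{Len}\ge\delta/3$.

For part (a), use (14) with $k=s-1$ and $3n\rho^2=\log(1+cp/s^2)$. The term $n^{-1/2}$ comes from comparing $\theta_0=0$ with $\theta_0=ce_1/\sqrt n$, at $\Sigma=\mathrm I$ and $\sigma=1$.

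For part (b), we connect $T$ to $Y$ through a chain of $K$ hidden directions. The sign of $\theta_{0,1}$ will depend on the whole chain, while the data reveal only short pieces of it.

#### 4.4.1 A hidden chain

Put
$$\Lambda=(\bar p/n)^{1/4}\ge(\log n)^5,\qquad\varrho=\frac{\log\Lambda}{20\sqrt{\log n}} .$$
For large $n$ we have $K=o(\log n)$, $\Lambda^{K-2}\ge n$, and
$$\max\Big(\frac1{\log n},\frac{\log n}{400K^2}\Big)\le\varrho^2\le\frac{\log n}{6400}.$$
Let $\lambda_0$ be a small constant; $c_0$ is chosen after $\lambda_0$. Take $m\ge n^{1/3}$ such that $\lambda:=m\varrho^2/n\le\lambda_0$. Then $m\le n\log n$.

Choose $K$ disjoint blocks of $P=\lfloor(\bar p-1)/K\rfloor$ coordinates of $\widetilde X$. Each coordinate in a block is independently *active* with probability $\pi_0=m/P$, and carries an independent uniform sign $\epsilon_j$. Let $v_k$ equal $\varrho\epsilon_j/\sqrt n$ at the active coordinates of block $k$, and zero elsewhere. With probability $1-o(1)$, all $\|v_k\|_2^2$ lie in $[\lambda/2,2\lambda]$. With $V=(v_1,\dots,v_K)$, set
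$$b=v_1,\qquad\Gamma=\mathrm I+\sum_{k<K}(v_k+v_{k+1})(v_k+v_{k+1})^{\mathsf T}=\mathrm I+VJV^{\mathsf T}.\tag{15}$$
The matrix $J$ is tridiagonal, its entries next to the diagonal equal $1$, and $0\preceq J\preceq4\mathrm I$. Let $S$ be one more independent uniform sign.

**Lemma 4.1.** *Let $|\gamma|\le1$. Let $\zeta$ vanish at inactive coordinates. At active coordinates let its entries be independent of each other and of all signs, with laws on $[-1,1]$ that depend only on the block. In (12) and (15), take*
$$a=S\gamma v_K+\varrho\,\zeta/\sqrt n .$$
*Then the total variation distance between the laws of the data given $S=1$ and given $S=-1$ tends to zero.*

*Proof.* Introduce independent vectors $H_1,\dots,H_{K-1}\sim\mathsf N(0,\mathrm I_n)$. Put $H_0=T$, $H_K=S\gamma Y$ and $B_k=H_{k-1}+H_k$. Inactive columns of the design are standard Gaussian vectors, with density $\phi$. An active column $j$ in block $k$ is
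$$G_j+\frac\varrho{\sqrt n}(\epsilon_jB_k+\zeta_jY),\qquad G_j\sim\mathsf N(0,\mathrm I_n).\tag{16}$$
Given $\Xi=(S,Y,T,H)$, the columns are independent. Those in block $k$ have density $(1-\pi_0)\phi+\pi_0q_\Xi$, where $q_\Xi$ is the density of (16).

Let $\mathcal I=\mathbb E[\mathbb E(S|\text{data})^2]$. The distance in question is $\mathrm{TV}=\mathbb E|\mathbb E(S|\text{data})|$, so $\mathrm{TV}^2\le\mathcal I\le\mathrm{TV}$. We may therefore modify the experiment a bounded number of times, provided each modification either does not decrease $\mathcal I$ or costs $o(1)$ in total variation. The vectors $Y,T$ remain observed throughout.

*Erasing columns.* Replace $q_\Xi$ by
$$\widetilde q_\Xi=\min(q_\Xi,\Lambda\phi)+\phi\int(q_\Xi-\Lambda\phi)_+\ \le\ 2\Lambda\phi .$$
With probability $1-o(1)$, the vectors $Y,T,H_k$ all have squared norm at most $2n$. In that case $q_\Xi$ is a mixture of Gaussian shifts of length at most $5\varrho$. By convexity and the Gaussian tail bound for the log-likelihood ratio,
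$$\int(q_\Xi-\Lambda\phi)_+\le\exp\Big(-\frac{(\log\Lambda)^2}{200\varrho^2}\Big)=n^{-2}.$$
The replacement thus costs $Kmn^{-2}+o(1)=o(1)$.

If $q',q''$ are any two mixtures of the densities $\widetilde q_\Xi$, then, since $\pi_0\le1/2$,
$$\chi^2\big((1-\pi_0)\phi+\pi_0q'\,\big\|\,(1-\pi_0)\phi+\pi_0q''\big)\le2\pi_0^2\int\frac{(q'-q'')^2}\phi\le\eta_1\,\chi^2(q'\|q''),$$
where $\eta_1=4\pi_0^2\Lambda<1$. By Lemma A.2, we may pass to the experiment in which each column is *retained* with probability $\eta_1$ and is then drawn from $\widetilde q_\Xi$. The other columns are erased. The expected number of retained columns is
$$M=KP\eta_1\le8n(\log n)^4/\Lambda^3\le n .$$
So we can return from $\widetilde q_\Xi$ to $q_\Xi$ at cost $o(1)$. We then reveal the $\zeta_j$ and subtract their contribution from (16).

*Erasing entries.* At cost $o(1)$, condition each entry of $Y,T,H_1,\dots,H_{K-1}$ to be at most $2\sqrt{\log n}$ in magnitude. These entries remain independent and symmetric. Each entry of a retained column is now $\mathsf N(x,1)$, with
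$$x=\varrho\,\epsilon_jB_{k,i}/\sqrt n,\qquad|x|\le r:=(\log n)/\sqrt n .$$

Let $\mu,\nu$ be laws on $[-r,r]$, and let $\varphi$ be the standard normal density on $\mathbb R$. We have $(\nu*\varphi)(z)\ge\varphi(z)e^{-r(|z|+1)}$. For $|x|\le r$ we also have
$$|\varphi(z-x)-\varphi(z)|\le r(|z|+1)e^{r(|z|+1)}\varphi(z).$$
Applying Cauchy–Schwarz to $\int\{\varphi(z-x)-\varphi(z)\}\,(\mu-\nu)(dx)$ therefore gives
$$\chi^2(\mu*\varphi\|\nu*\varphi)\le\eta_2\,\chi^2(\mu\|\nu),\qquad\eta_2=C(\log n)^2/n .$$
Apply Lemma A.2 again, with the signs $\epsilon_j$ added to $\Xi$. In the resulting experiment, each entry $(i,j)$ of a retained column is *open* with probability $\eta_2$, in which case $\epsilon_jB_{k,i}$ is observed exactly. The other entries are erased.

*Components are small.* The open entries form a bipartite graph on rows and retained columns, independent of all other variables. A component with at least $K$ columns contains a tree grown from one column in $K-1$ steps. Each step attaches a new column, either to a row of the tree, or through a new row to a column of the tree. The expected number of such trees is at most
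$$M\big\{MK(\eta_2+n\eta_2^2)\big\}^{K-1}\le n\Big\{\frac{C(\log n)^9}{\Lambda^3}\Big\}^{K-1}\le n\Lambda^{-(K-1)}\le\frac1\Lambda .$$
So with probability $1-o(1)$, every component misses some block.

*Small components carry no information.* Given the graph and $S$, the observations in different components are independent. Consider a component that misses block $k$. Change the sign of $S$. In the rows of the component, change the signs of $H_k,\dots,H_{K-1}$. For its columns in blocks after $k$, change the sign of $\epsilon_j$.

This map preserves the joint law and fixes $Y$ and $T$. It fixes $B_l$ for $l<k$ and negates $B_l$ for $l>k$. Every observed product $\epsilon_jB_{l,i}$ is therefore unchanged. So the observations in the component have the same law under both values of $S$. Hence $\mathcal I=o(1)$. ∎

#### 4.4.2 The second bound of part (b)

Take $m=s/(4K)$ and $a=Sv_K$. Then $\lambda\ge cs\log n/(K^3n)$, and Lemma 4.1 applies with $\zeta=0$. The vector $\beta=\Gamma^{-1}a$ lies in the span of the $v_k$. So with probability $1-o(1)$ it is $(s-1)$-sparse and the model is in $\mathcal G(s)$.

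Let $E=V^{\mathsf T}V$, a diagonal matrix. Then $V^{\mathsf T}\Gamma^{-1}V=(E^{-1}+J)^{-1}$. Since $J$ is tridiagonal, Cramer's rule gives
$$\langle b,\beta\rangle=\frac{S(-1)^{K-1}}{\det(E^{-1}+J)},\qquad0<\det(E^{-1}+J)\le(3/\lambda)^K .$$
By (13), the priors given by $S=1$ and $S=-1$ are separated by $c(\lambda/3)^K$. This proves the bound.

#### 4.4.3 The first bound of part (b)

Now take $\lambda=\lambda_0$, that is, $m=\lambda_0n/\varrho^2$. The vector $\Gamma^{-1}v_K$ is no longer $s$-sparse. We imitate a multiple of it by a sparse random vector. Put
$$D=\lceil\log n\rceil,\qquad\gamma=\frac s{8DKm},\qquad w=\gamma\,(\mathrm I+\lambda J)^{-1}e_K\in\mathbb R^K .$$
Then $cs/(K^3n)\le\gamma\le Cs/n$, $|w_k|\le\gamma$ and $D\gamma^2\le1$. By Cramer's rule,
$$\lambda|w_1|=\frac{\gamma\lambda^K}{\det(\mathrm I+\lambda J)}\ge e^{-CK}\frac sn .\tag{17}$$

For each active $j$ in block $k$, draw $U_j$ independently from Lemma A.3, with parameters $D$ and $w_k$. Set $\beta_j=S\varrho\epsilon_jU_j/\sqrt n$, set $\beta_j=0$ elsewhere, and let $a=\Gamma\beta$.

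*The prior is supported on the class.* We have $\mathbb E\|\beta\|_0\le2DKm\gamma=s/4$. So with probability $1-o(1)$, $\|\beta\|_0\le s-1$ and $\|a\|_2^2\le16s\varrho^2/n\le c_0$. The model is then in $\mathcal G(s)$.

*The coefficients are separated.* Since $\mathbb EU_j=w_k$, we have $\mathbb E(V^{\mathsf T}\beta\,|\,S)=S\lambda w$. By Lemma A.3,
$$\mathbb E\|V^{\mathsf T}\beta-S\lambda w\|_2^2\le Km\,\frac{\varrho^4}{n^2}\,28\gamma\le\frac{s\log n}{n^2}.\tag{18}$$
As $s\ge\sqrt n$ and $e^{CK}=n^{o(1)}$, this fluctuation is negligible compared with (17). Hence $\langle b,\beta\rangle=S\lambda w_1\{1+o_P(1)\}$. The two priors are separated by $e^{-CK}s/n$.

*The data distributions are close.* First replace $a=\beta+VJV^{\mathsf T}\beta$ by $\bar a=\beta+S\lambda VJw$. Given the parameters, Pinsker's inequality bounds the cost in total variation by $\frac12\sqrt n\,\|a-\bar a\|_2$. With probability $1-o(1)$ we have $\|VJ\|\le1$. So by (18), the average cost is at most $\frac12\sqrt{c_0}+o(1)$.

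Since $(\mathrm I+\lambda J)w=\gamma e_K$,
$$\bar a=S\gamma v_K+\varrho\,\zeta/\sqrt n,\qquad\zeta_j=S\epsilon_j(U_j-w_k)\ \text{ for active $j$ in block $k$}.$$
Next multiply each $\zeta_j$ by a new independent uniform sign. Conditionally on $S\epsilon_j$, this preserves the first $D$ moments of $\zeta_j\in[-1,1]$.

In (16), $\zeta_j$ multiplies a vector of squared length $r^2=\varrho^2\|Y\|_2^2/n$. When $\|Y\|_2^2\le2n$, we have $r^2\le D/3200$. Expanding the two Gaussian mixtures in Hermite polynomials bounds the cost for one column by
$$\Big(\sum_{l>D}\frac{r^{2l}}{l!}\Big)^{1/2}\le\Big(\sum_{l>D}\Big(\frac e{3200}\Big)^l\Big)^{1/2}\le n^{-3}.$$
The total cost is $o(1)$, and Lemma 4.1 now applies. The two original mixtures are thus within $\sqrt{c_0}+o(1)\le1/10$ in total variation. ∎

### 4.5 Proof of Proposition 3.4

Let $\|\xi\|_\infty\le\sqrt L$. Run Step 4 with every coordinate declared heavy and $t_j=\sqrt L/20$. The bounds on $S_1$ and $S_2$ used only $|c_j|\le Ct_j\le C\sqrt L$ and $e^{t_j^2}\le CB$, so they still hold, and now $\ell\le2$. For $S_3$ we have $\sum_jc_j^2\omega_j^2\le CpLB^8\le Cs^2$. So $\langle\xi,\theta_0\rangle$ is estimated within $Cs/\sqrt n$, with probability at least $1-\alpha/3$.

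Let $\mathbf X$ be the design of the other half, with $n'=n/2$ rows, and let $k=\lfloor cn/\log(ep/n)\rfloor$. By Lemma A.1(a), with high probability $\|\mathbf Xw\|_2\asymp\sqrt n\|w\|_2$ for all $k$-sparse $w$.

Following [CRT06], cut an arbitrary $w$ into blocks of $k$ entries of decreasing magnitude. The Euclidean norms of all blocks but the first sum to at most $\|w\|_1/\sqrt k$. Hence
$$\|w\|_2\le C\|\mathbf Xw\|_2/\sqrt n+C\|w\|_1/\sqrt k .$$
By convex duality, $e_1=\mathbf X^{\mathsf T}v/n'+\xi'$ for some $v,\xi'$ that depend only on $\mathbf X$, with $\|v\|_2\le C\sqrt n$ and $\|\xi'\|_\infty\le C/\sqrt k$.

Estimate $\theta_{0,1}$ by $\langle v,Y\rangle/n'$ plus an estimate of $\langle\xi',\theta_0\rangle$, obtained by rescaling $\xi'$ and applying the first paragraph. With probability at least $1-\alpha$, the error is at most $C/\sqrt n+Cs/\sqrt{nkL}$. The second term dominates, and it has the stated order. ∎

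## A Proofs of the technical lemmas

**Lemma A.1.** *Let $(U_a,V_a)$, $a\le N$, be i.i.d. pairs with $U_a\in\mathbb R^p$, $\|U_a\|_{\psi_2},\|V_a\|_{\psi_2}\le1$ and $N\ge\log p$. Put $E=N^{-1}\sum_aU_aV_a^{\mathsf T}-\mathbb EU_1V_1^{\mathsf T}$ and $h_k=k\log(ep/k)$. Each of the following holds with probability at least $1-p^{-4}$.*

*(a) If $V_a\in\mathbb R^p$ and $h_k\le N$, then $\|E\|_{[k]}\le C\sqrt{h_k/N}$.*

*(b) If $V_a$ is scalar, then $\sqrt NE\in C\mathcal K$.*

*Proof.* Take a $1/4$-net of the unit sphere on each support of size $k$. Together these nets have at most $e^{4h_k}$ points, and $h_k\ge\log(ep)$. Products of sub-gaussian variables are sub-exponential. Bernstein's inequality and a union bound give (a). For $h_k\le N$ they also give $\|\sqrt NE\|_{(k)}\le C\sqrt{h_k}$ in (b), with failure probability at most $e^{-6h_k}$.

Now let $h_k>N$. By Chernoff's bound, $\sum_a\langle U_a,v\rangle^2\le Ch_k$ at all net points $v$, except with probability $e^{-6h_k}$. Also $\sum_aV_a^2\le CN$, except with probability $e^{-6N}$. Cauchy–Schwarz gives $\sqrt N|\langle v,E\rangle|\le C\sqrt{h_k}$ again. A union bound over $k$ completes the proof. ∎

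The next lemma is the comparison step of information percolation [PW20, AB20].

**Lemma A.2.** *Let the sign $S$ and an observation $O_0$ be functions of a random element $\Xi$. Given $\Xi$, let $O_1,\dots,O_d$ be independent, with kernels $\mathsf K_j$. Suppose that kernels $\mathsf K_j'$ and a number $\eta\le1$ satisfy*
$$\chi^2(\mu\mathsf K_j\|\nu\mathsf K_j)\le\eta\,\chi^2(\mu\mathsf K'_j\|\nu\mathsf K'_j)$$
*for all laws $\mu\ll\nu$ of $\Xi$. Independently for each $j\ge1$, replace $O_j$ by a draw from $\mathsf K_j'$ with probability $\eta$, and by an erasure symbol otherwise. Then $\mathbb E[\mathbb E(S|\mathrm{data})^2]$ does not decrease.*

*Proof.* Replace one observation at a time, conditioning on all the others. Let $\nu$ be the conditional law of $\Xi$, let $w=\nu(S=1)$, and let $\mu=\nu(\,\cdot\,|S=1)$. There is nothing to prove if $w=0$. By Bayes' rule, observing $O_j$ raises the second moment of the posterior mean by $4w^2\chi^2(\mu\mathsf K_j\|\nu\mathsf K_j)$. Observing its replacement raises it by $4w^2\eta\,\chi^2(\mu\mathsf K_j'\|\nu\mathsf K_j')$. ∎

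**Lemma A.3.** *Let $D\ge1$ be an integer and let $Dw^2\le1$. There is a random variable $U$ with $|U-w|\le1$ such that*
$$\mathbb E(U-w)^l=0\ \text{ for all odd }l\le D,\qquad\mathbb P(U\ne0)\le2D|w|,\qquad\mathbb EU^2\le28|w| .$$

*Proof.* By symmetry, assume $w\ge0$. M. Riesz's interpolation formula [Zyg59, Ch. X] states that every trigonometric polynomial $\mathcal T$ of degree at most $D$ satisfies
$$\mathcal T'(\vartheta)=\sum_{r=1}^{2D}(-1)^{r+1}\omega_r\,\mathcal T(\vartheta+\vartheta_r),\qquad\vartheta_r=\frac{(2r-1)\pi}{2D},\qquad\omega_r=\frac1{4D\sin^2(\vartheta_r/2)},$$
and that $\sum_r\omega_r=D$. Define a positive measure on $[-1,1]$ by
$$\nu=\int_0^{\arcsin w}\sum_r\omega_r\,\delta_{(-1)^{r+1}\sin(\vartheta+\vartheta_r)}\,d\vartheta .$$
Let $f$ be an odd polynomial of degree at most $D$. Applying the formula to $f(\sin\vartheta)$ and integrating gives $\int f\,d\nu=f(w)$.

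The mass of $\nu$ is at most $2Dw$. Since $\sin^2(\vartheta+\vartheta_r)\le2w^2+8\sin^2(\vartheta_r/2)$ on the range of integration, we have $\int x^2d\nu\le2w(2Dw^2+4)\le12w$.

Let $U-w$ have law proportional to $\delta_{-w}+\nu$. Its odd moments up to order $D$ vanish, and $\mathbb P(U\ne0)\le2Dw$. Finally, $\mathbb EU^2\le\int(x+w)^2d\nu\le28w$. ∎
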